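\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Rapid decay for Helly groups\\ and other combable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We approach the norm convergence of Fourier series in reduced group C*-algebras through large-scale geometry. We show that a finitely generated group has the rapid decay property whenever it is combable and admits padded decompositions at linear scale. Both conditions are quasi-isometry invariants, and neither involves convexity. We then prove that they hold for every finitely generated group quasi-isometric to an injective metric space. Thus all Helly groups have rapid decay, among them all Garside groups and all Artin groups of spherical or FC type. The criterion also covers all automatic groups of finite Assouad--Nagata dimension. For these groups, the heat equation associated to the word length is solved by a norm-convergent Fourier series for any initial datum.
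\end{abstract}

\section{Introduction}

A function on the circle with a square-integrable derivative has an absolutely convergent Fourier series. The proof is one application of the Cauchy--Schwarz inequality, and it works because balls in $\Z$ grow slowly. In 1979, Haagerup \cite{Haa} found that the same kind of estimate survives in a group of exponential growth: the operator norm of an element in the reduced C*-algebra of a free group is dominated by a polynomially weighted $\ell^2$-norm of its Fourier coefficients. Jolissaint \cite{Jol} studied this phenomenon systematically under the name of \emph{rapid decay}, or property RD. It later became an ingredient in the work of Connes and Moscovici on the Novikov conjecture \cite{CM}, and in Lafforgue's work on the Baum--Connes conjecture \cite{Laf}.

Property RD also governs the convergence of Fourier series. Let $G$ be a finitely generated group with left regular representation $\lambda$. B\'edos and Conti \cite{BC1} measure a finite subset $E$ of $G$ by its \emph{Haagerup content} $c(E)$, the best constant in the inequality $\|\lambda(f)\|\leq c(E)\|f\|_2$ for functions $f$ supported in $E$. Rapid decay means that the content of balls grows polynomially. In \cite{BC2} they show that a bound on this growth allows one to carry out Fourier's solution of the heat equation inside $C^*_r(G)$. Their nonamenable examples, such as free groups, Coxeter groups and hyperbolic groups, all rest on a known instance of property RD. The difficult part of this program is therefore to estimate $c(E)$.

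Such estimates have mostly been obtained by studying triangles. One tries to attach to each triangle in $G$ a centre which is determined, up to polynomially many choices, by any one of the three sides (see \cite{Sap}). This works for hyperbolic groups, cocompactly cubulated groups \cite{CR} and mapping class groups \cite{BM}. Refinements handle cocompact lattices in $SL_3$ over a local field and some of their relatives \cite{RRS, Laf0, Cha0, BN}. The method already runs into trouble for lattices in $Sp_4$, and Chatterji's survey \cite{Cha} lists Artin groups, cocompact lattices of higher rank and CAT(0) groups among the open cases. For Artin groups, the known results concern chiefly braid groups \cite{BM} and groups of large type \cite{CHR}. For cocompact lattices, a decay condition more flexible than RD was recently established and used to prove the Baum--Connes conjecture \cite{Dec}.

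In this paper we prove property RD from two coarse hypotheses, without any description of triangles. The first is that $G$ is \emph{combable}, as are automatic groups and CAT(0) groups. The second is that $G$ is \emph{linearly decomposable}: every finite subset can be cut at random into pieces of diameter $O(r)$, so that a set of diameter $r$ stays in one piece with probability bounded below. Together they imply rapid decay, cf.~Theorem \ref{main}. The second hypothesis follows from finite Assouad--Nagata dimension, so every combable group of finite Assouad--Nagata dimension has property RD. This includes the lattices in Valette's conjecture, cf.~Example \ref{lattices}.

Our main application needs no assumption on the dimension. We show in Theorem \ref{injective} that \emph{every finitely generated group which is quasi-isometric to an injective metric space has property RD}. This covers all Helly groups \cite{CCGHO}, and hence, by the work of Huang and Osajda \cite{HO}, all Garside groups and all Artin groups of spherical type or of FC type. To our knowledge, property RD was not known for any of these classes.

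The proof of the criterion replaces triangles by long random paths. Given $f\geq 0$ supported in the ball $B(r)$, we confine the associated random walk to a set of diameter $O(r)$, losing a constant factor at each step. The combing fills in simplices spanned by the points of a trajectory, and these simplices are thin once their dimension is large. Ramsey's theorem then yields three consecutive stretches of the trajectory which determine almost the same point of $G$. Combined with the Markov property, this gives
\[ c(B(r))\leq C\,c(B(r/2)) \]
with $C$ independent of $r$, and polynomial growth follows.

Several ingredients have antecedents. Padded decompositions come from the theory of metric embeddings \cite{CKR, LN}, and our confinement step is an instance of operator norm localization \cite{CTWY}. Thin simplices and the use of metric differentiation are familiar from the study of asymptotic rank \cite{Kle, Wen, GL}. Our use of Ramsey's theorem resembles Kalton's in \cite{Kal}. The configuration excluded in Lemma \ref{strainer} is of the kind that detects Dress's combinatorial dimension \cite{Dre, Lang}.

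The article is arranged as follows. Section 2 recalls what we need about Haagerup content, combings, decompositions and injective spaces. The criterion is proved in Section 3. In Section 4 we decompose injective spaces and go through a number of examples. Section 5 returns to the heat equation, and the last section collects questions that we have not been able to answer.

\section{Preliminaries}

In all that follows, $G$ is a finitely generated group with identity $e$ and word length $|\cdot|$. We set $d(g,h)=|g^{-1}h|$ and $B(r)=\{g\in G: |g|\leq r\}$. A map $w:G^k\to G$ is called \emph{equivariant} if $w(gy_1,\dots,gy_k)=g\,w(y_1,\dots,y_k)$ for all $g,y_1,\dots,y_k\in G$.

\subsection{}
For a finitely supported function $f$ on $G$ we write $\lambda(f)=\sum_g f(g)\lambda(g)$. The \emph{Haagerup content} of a nonempty finite set $E\subseteq G$ is
\[ c(E)=\sup\{\|\lambda(f)\| : \operatorname{supp} f\subseteq E,\ \|f\|_2\leq 1\}. \]
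It increases with $E$ and is invariant under conjugation. By duality in $\ell^2(E)$,
\begin{equation}\label{dual}
\sum_{g\in E}|\langle\lambda(g)\eta,\eta\rangle|^2\leq c(E)^2\,\|\eta\|_2^4\qquad(\eta\in\ell^2(G)).
\end{equation}
The group $G$ has \emph{property RD} if $c(B(r))$ is bounded by a polynomial in $r$. This is called polynomial H-growth in \cite{BC1, BC2}. Summing over spheres, one then finds $C,s>0$ such that
\begin{equation}\label{sobolev}
\|\lambda(f)\|\leq C\,\|(1+|\cdot|)^s f\|_2
\end{equation}
for all finitely supported $f$.

\subsection{}\label{combings}
We say that $G$ is \emph{combable} if there are an integer $K\geq1$ and maps $p_g:\{0,1,2,\dots\}\to G$, one for each $g\in G$, such that $p_g(0)=e$, $p_g(j)=g$ for $j\geq K|g|$, and
\[ d(p_g(j),p_h(k))\leq K\big(d(g,h)+|j-k|\big) \]
for all $g,h,j,k$. Thus our combings are synchronous and of linear length. Taking $h=e$ and $k=j$, we get $|p_g(j)|\leq K|g|$. Automatic groups are combable \cite[Sections 2.3 and 3.3]{Eps}.

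Suppose that $\phi:G\to X$ is a quasi-isometry to a metric space, and put $o=\phi(e)$. Assume that there is a Lipschitz map $P:X\times[0,\infty)\to X$ with
\begin{equation}\label{contraction}
P(x,0)=o,\qquad P(x,t)=x\quad\text{for } t\geq d(o,x).
\end{equation}
Then $G$ is combable. Indeed, compose $(g,j)\mapsto P(\phi(g),j)$ with a quasi-inverse of $\phi$, and correct the initial and final values by bounded amounts. Additive errors are absorbed in $K$, since $d(g,h)+|j-k|$ is an integer. When $X$ is CAT(0), the geodesics issuing from $o$ provide such a map $P$.

\subsection{}
By a random partition of a finite set we mean a probability distribution on the set of its partitions.

\begin{definition}\label{LD}
A metric space $X$ is \emph{linearly decomposable} if there are constants $a,\kappa,r_0\geq1$ with the following property. For every $r\geq r_0$ and every finite set $Y\subseteq X$, there is a random partition of $Y$ into pieces of diameter at most $ar$, such that each subset of $Y$ of diameter at most $r$ lies in a single piece with probability at least $1/\kappa$.
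\end{definition}

This is a large-scale form of the padded decomposability of \cite{LN}. Pulling back partitions shows that it is invariant under quasi-isometries.

A metric space has \emph{Assouad--Nagata dimension} at most $n$ if, for some $b>0$ and all $s>0$, it is covered by $n+1$ families of sets of diameter at most $bs$, such that no set of diameter at most $s$ meets two members of the same family \cite[Proposition 2.5]{LS}. The next two facts are standard (cf.~\cite{NS, CKR}).

\begin{lemma}\label{nagata}
A metric space of finite Assouad--Nagata dimension is linearly decomposable.
\end{lemma}
\begin{proof}
Take $s=2r$ and choose one of the $n+1$ families uniformly at random. Enlarge each member by adding all points within distance $r$ of one of its points. The enlarged sets are disjoint. Intersect them with $Y$ and complete by singletons. A set of diameter at most $r$ lies in one piece as soon as it meets a member of the chosen family, which has probability at least $1/(n+1)$.
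\end{proof}

\begin{lemma}\label{onescale}
Let $s>0$. Every finite set $Y\subseteq G$ has a random partition into pieces of diameter at most $2s$, such that each subset of diameter at most $s$ lies in a single piece with probability at least $1/|B(2s)|$.
\end{lemma}
\begin{proof}
Order $Y$ uniformly at random, and assign each $y\in Y$ to the first point of $Y$ within distance $s$ of $y$. If $S$ has diameter at most $s$ and $y_0\in S$, then all of $S$ is assigned to $y_0$ whenever $y_0$ comes first in $Y\cap y_0B(2s)$.
\end{proof}

\subsection{}\label{prelinj}
A metric space $X$ is \emph{injective} if every $1$-Lipschitz map from a subset of a metric space into $X$ has a $1$-Lipschitz extension to the whole space. By \cite{AP}, this is equivalent to \emph{hyperconvexity}: a family of closed balls $\overline B(x_i,r_i)$ has a common point whenever $d(x_i,x_j)\leq r_i+r_j$ for all $i,j$. We refer to \cite{Lang} for background.

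Give $X\times[0,\infty)$ the sum metric. The conditions (\ref{contraction}) define a $1$-Lipschitz map on a subset of this space, and the map extends when $X$ is injective. Hence a group quasi-isometric to an injective space is combable.

\subsection{}
We will use Kirchheim's theorem \cite[Theorem 2]{Kir}. If $F$ is a Lipschitz map from $\R^m$ to a metric space, then for almost every $u\in\R^m$ there is a seminorm $\|\cdot\|_u$ on $\R^m$ such that
\begin{equation}\label{kirchheim}
d(F(v),F(v'))=\|v-v'\|_u+o\big(|v-u|+|v'-u|\big)\qquad\text{as } v,v'\to u.
\end{equation}
We will also use the finite Ramsey theorem. Given $k,q,h\in\N$, there is $M$ such that every colouring of the $k$-element subsets of $\{1,\dots,M\}$ with $q$ colours is constant on the $k$-element subsets of some set of size $h$.

\section{A criterion for rapid decay}

In this section $G$ is combable, with constant $K$, and linearly decomposable, with constants $a,\kappa,r_0$. We may take $a$ to be an integer. We fix an integer $m\geq1$ such that
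\begin{equation}\label{choicem}
\Big(1+\frac1{9a}\Big)^m>\kappa .
\end{equation}
We let $\Delta=\{u\in[0,1]^{m+1}: u_0+\dots+u_m=1\}$ be the standard $m$-simplex, with faces $\Delta_j=\{u\in\Delta:u_j=0\}$.

\subsection{Thin simplices}

We first observe that $G$ does not contain large pieces of an $m$-dimensional normed space.

\begin{lemma}\label{normed}
There is no $m$-dimensional real normed space $V$ with the following property: for every finite set $S\subseteq V$, there are arbitrarily large $t>0$ and maps $\iota:S\to G$ such that
\[ \big|\,t^{-1}d(\iota(x),\iota(y))-\|x-y\|\,\big|\leq1\qquad(x,y\in S). \]
\end{lemma}
\begin{proof}
Suppose that $V$ is such a space. Let $\Omega$ be its closed ball of radius $Q>1$ about $0$. Choose a finite set $S\subseteq\Omega$ and a Borel map $\pi:\Omega\to S$ moving each point by at most $1$. Choose $t\geq r_0$ and $\iota$ as in the statement. Then $\iota\circ\pi$ satisfies the displayed inequality on $\Omega$, with $3$ in place of $1$.

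Apply Definition \ref{LD} to $\iota(S)$ with $r=5t$, and pull back to $\Omega$. We obtain a random partition of $\Omega$ into finitely many Borel sets of diameter at most $5a+3\leq 8a$. Each open unit ball contained in $\Omega$ lies in a single piece with probability at least $1/\kappa$.

For a piece $P$, let $P^-$ be the closed set of centres of open unit balls contained in $P$. A homothety of ratio $1+1/(9a)$ centred at a point of $P$ moves each point of $P^-$ by less than $1$, so it maps $P^-$ into $P$. Thus $\vol(P^-)\leq(1+1/(9a))^{-m}\vol(P)$. Summing over the pieces and taking expectations, we get
\[ \frac1\kappa\Big(1-\frac1Q\Big)^m\vol(\Omega)\leq\Big(1+\frac1{9a}\Big)^{-m}\vol(\Omega). \]
For large $Q$ this contradicts (\ref{choicem}).
\end{proof}

\begin{proposition}\label{thin}
For all $C,\varepsilon>0$ there is $R_0$ with the following property. If $R\geq R_0$ and $F:\Delta\to G$ satisfies
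\begin{equation}\label{lip}
d(F(u),F(v))\leq C\big(R\,\|u-v\|_\infty+1\big)\qquad(u,v\in\Delta),
\end{equation}
then there are $u\in\Delta$ and $u^{0}\in\Delta_0,\dots,u^{m}\in\Delta_m$ such that $d(F(u),F(u^{j}))\leq\varepsilon R$ for all $j$.
\end{proposition}
\begin{proof}
Otherwise there are counterexamples $F_i$ with $R_i\to\infty$. By (\ref{lip}) and the Arzel\`a--Ascoli argument, we may assume that the pseudometrics $R_i^{-1}d(F_i(u),F_i(v))$ converge uniformly on $\Delta\times\Delta$ to a pseudometric $\varrho$. It satisfies $\varrho(u,v)\leq C\|u-v\|_\infty$.

Let $h_j(u)$ be the $\varrho$-distance from $u$ to $\Delta_j$. Our assumption gives $\max_jh_j(u)\geq\varepsilon$ for every $u\in\Delta$. Hence
\[ h=\frac{(h_0,\dots,h_m)}{h_0+\dots+h_m} \]
is a Lipschitz map from $(\Delta,\varrho)$ to $\Delta$, and so also a Lipschitz map for the usual metric. It sends each face $\Delta_j$ into itself. It therefore has degree one, and is surjective. By the area formula, its derivative is invertible on a set of positive measure.

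Apply Kirchheim's theorem to the map from $\Delta$ onto the metric space associated to $\varrho$. We find an interior point $u$ at which (\ref{kirchheim}) holds and $Dh(u)$ is invertible. Since $h$ is Lipschitz for $\varrho$, we have $|Dh(u)x|\leq C'\|x\|_u$ for some $C'$ and all $x$. So $\|\cdot\|_u$ is a norm on the tangent space $V$ of $\Delta$.

Let $S\subseteq V$ be finite. For some small $\tau>0$ we have
\[ \big|\,\tau^{-1}\varrho(u+\tau x,u+\tau y)-\|x-y\|_u\big|\leq\tfrac12\qquad(x,y\in S). \]
For all large $i$, the map $\iota(x)=F_i(u+\tau x)$ then satisfies the inequality of Lemma \ref{normed} with $t=\tau R_i$. This contradicts that lemma.
\end{proof}

\subsection{Three consecutive centres}

For a finite sequence $(y_i)$ and a set of indices $I$, we write $y_I$ for the corresponding subsequence, in increasing order. The notation $I<J$ means that $\max I<\min J$.

\begin{proposition}\label{centres}
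For every $\varepsilon>0$ there is $M\in\N$ such that, for every sufficiently large integer $R$, there is a set $\mathcal W$ of at most $M$ equivariant maps $G^{m+1}\to G$ with the following property. Whenever $y_1,\dots,y_M\in G$ have mutual distances at most $R$, there are $w\in\mathcal W$ and $(m+1)$-element sets $I_1<I_2<I_3$ in $\{1,\dots,M\}$ such that
\[ \operatorname{diam}\{w(y_{I_1}),\,w(y_{I_2}),\,w(y_{I_3})\}\leq\varepsilon R. \]
\end{proposition}
\begin{proof}
Set $L=(K+1)^mR$. For $u\in\Delta$ and $y=(y_0,\dots,y_m)\in G^{m+1}$, define $z_0=y_0$ and
\[ z_i=y_i\;p_{y_i^{-1}z_{i-1}}\big(\lfloor L\max(0,1-mu_i)\rfloor\big)\qquad(1\leq i\leq m). \]
Put $w_u(y)=z_m$. Each map $w_u$ is equivariant.

Assume that $y$ has diameter at most $R$. Since $d(y_i,z_i)\leq K\,d(y_i,z_{i-1})$, induction gives $d(y_i,z_{i-1})\leq(K+1)^{i-1}R$. Hence $K\,d(y_i,z_{i-1})\leq L$. It follows that $z_i=z_{i-1}$ if $u_i=0$, while $z_i=y_i$ if $u_i\geq1/m$. If $u_0=0$, the latter case occurs for some $i\geq 1$. So, on tuples of diameter at most $R$,
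\begin{equation}\label{forget}
w_u(y)\text{ does not depend on }y_j\text{ when }u\in\Delta_j .
\end{equation}
Moreover, writing $z_i(u)$ to show the dependence on $u$, we have
\[ d(z_i(u),z_i(v))\leq K\big(d(z_{i-1}(u),z_{i-1}(v))+mL\|u-v\|_\infty+1\big). \]
Thus $u\mapsto w_u(y)$ satisfies (\ref{lip}), with $C$ depending only on $K$ and $m$.

Set $\varepsilon'=\varepsilon/(4m+4)$, fix an integer $n\geq4C/\varepsilon'$, and let $\Delta(n)$ be the finite set of points of $\Delta$ with coordinates in $\frac1n\Z$. Each point of $\Delta$ is within $1/n$ of a point of $\Delta(n)$ lying in the same faces. Take $R\geq 4C/\varepsilon'$ so large that Proposition \ref{thin} applies with $C$ and $\varepsilon'$. After rounding, we find for every tuple $y$ of diameter at most $R$ points $u\in\Delta(n)$ and $u^j\in\Delta(n)\cap\Delta_j$ with
\begin{equation}\label{close}
d(w_u(y),w_{u^j}(y))\leq2\varepsilon'R\qquad(0\leq j\leq m).
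\end{equation}

Now let $y_1,\dots,y_M$ be as in the statement. Colour each $(m+1)$-element set $I$ by a choice of $(u,u^0,\dots,u^m)$ satisfying (\ref{close}) for $y_I$. The number of colours does not depend on $R$. If $M$ is large enough, there is therefore a set $H$ of $3(m+1)$ indices on which the colour is constant, say $(u,u^0,\dots,u^m)$.

If two increasing tuples $I,I'$ in $H$ differ only in position $j$, then $w_{u^j}(y_I)=w_{u^j}(y_{I'})$ by (\ref{forget}). Hence $d(w_u(y_I),w_u(y_{I'}))\leq4\varepsilon'R$. If $I<J$ are in $H$, we can pass from $I$ to $J$ through increasing tuples by replacing one entry at a time, starting with the last. This gives
\[ d(w_u(y_I),w_u(y_J))\leq4(m+1)\varepsilon'R=\varepsilon R. \]
It remains to split $H$ into three consecutive blocks, to take $\mathcal W=\{w_u:u\in\Delta(n)\}$, and to ensure that $M\geq|\Delta(n)|$.
\end{proof}

\subsection{The Haagerup content of balls}

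The next lemma holds in any group. It bounds the weight of those paths whose centre falls in a prescribed set.

\begin{lemma}\label{paths}
Let $f,\eta,\zeta$ be nonnegative finitely supported functions on $G$. Let $k\geq1$, let $w:G^{k+1}\to G$ be equivariant, and let $U\subseteq G$ be finite and nonempty. Then
\[ \sum_{\substack{y_0,\dots,y_k\in G\\ w(y_0,\dots,y_k)\in U}}\eta(y_0)\,\zeta(y_k)\prod_{i=1}^kf(y_{i-1}^{-1}y_i)\ \leq\ c(UU^{-1})\,\|f^{*k}\|_2\,\|\eta\|_2\,\|\zeta\|_2 . \]
\end{lemma}
\begin{proof}
Write each path as $y\omega$, where $y=y_0$ and $\omega=(\omega_0,\dots,\omega_k)$ starts at $e$. Let $\gamma=\omega_k$, and give $\omega$ the weight $\prod_if(\omega_{i-1}^{-1}\omega_i)$. The condition $w(y\omega)\in U$ reads $y\in Uw(\omega)^{-1}$.

The paths $\omega$ ending at $\gamma$ have total weight $f^{*k}(\gamma)$. Among those of nonzero weight, choose one maximizing $\sum_{y\in Uw(\omega)^{-1}}\eta(y)\zeta(y\gamma)$, and call the maximum $\Phi(\gamma)$. Set $\Phi(\gamma)=0$ if there is no such path. The left-hand side is then at most
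\[ \sum_\gamma f^{*k}(\gamma)\Phi(\gamma)\leq\|f^{*k}\|_2\|\Phi\|_2 . \]
If $y$ and $y'$ belong to the same right translate of $U$, then $y'=gy$ with $g\in UU^{-1}$. Therefore
\begin{align*}
\|\Phi\|_2^2&\leq\sum_{g\in UU^{-1}}\ \sum_{y,\gamma\in G}\eta(y)\,\eta(gy)\,\zeta(y\gamma)\,\zeta(gy\gamma)\\
&=\sum_{g\in UU^{-1}}\langle\lambda(g)\eta,\eta\rangle\,\langle\lambda(g)\zeta,\zeta\rangle\ \leq\ c(UU^{-1})^2\,\|\eta\|_2^2\,\|\zeta\|_2^2,
\end{align*}
by the Cauchy--Schwarz inequality and (\ref{dual}).
\end{proof}

\begin{theorem}\label{main}
Every finitely generated group which is combable and linearly decomposable has property RD.
\end{theorem}
\begin{proof}
Set $\varepsilon=1/(4a^2)$ and let $M$ be given by Proposition \ref{centres}. Let $r\geq4ar_0$ be an integer so large that this proposition applies to $R=ar$.

Let $f\neq0$ be a nonnegative function supported in $B(r)$, with $f(g^{-1})=f(g)$. Let $T$ be the operator on $\ell^2(G)$ with the symmetric kernel $T(y,z)=f(y^{-1}z)$. The left and right regular representations are equivalent, so $\|T\|=\|\lambda(f)\|$.

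We begin by confining $T$. Choose a finitely supported unit vector $\xi_0\geq0$ with $\langle T\xi_0,\xi_0\rangle\geq\|T\|/2$, and partition its support at random at scale $r$. Since $T(y,z)=0$ when $d(y,z)>r$, the expected value of the sum of $\langle T1_A\xi_0,1_A\xi_0\rangle$ over all pieces $A$ is at least $\|T\|/(2\kappa)$. As $\sum_A\|1_A\xi_0\|_2^2=1$, there is a finite set $A$ of diameter at most $R$ such that
\begin{equation}\label{confined}
t:=\|1_AT1_A\|\geq\frac{\|T\|}{2\kappa}.
\end{equation}
By the Perron--Frobenius theorem, $1_AT1_A$ has a unit eigenvector $\xi\geq0$ with eigenvalue $t$. Replacing $A$ by the support of $\xi$, we may assume that $\xi>0$ on $A$.

Let $Y_1,\dots,Y_M$ be the Markov chain on $A$ with transition probabilities $T(y,z)\xi(z)/(t\xi(y))$, started from its stationary distribution $\xi^2$. Any $k+1$ consecutive terms take the values $y_0,\dots,y_k\in A$ with probability
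\begin{equation}\label{law}
t^{-k}\,\xi(y_0)\,\xi(y_k)\prod_{i=1}^kf(y_{i-1}^{-1}y_i).
\end{equation}

Proposition \ref{centres} applies to every trajectory, and there are at most $M4^M$ choices for $(w,I_1,I_2,I_3)$. We can thus fix one choice such that the three points $W_j=w(Y_{I_j})$ have mutual distances at most $\varepsilon R$ with probability at least $p=(M4^M)^{-1}$. Apply Definition \ref{LD} at the scale $\varepsilon R=r/(4a)$ to the finite set of all possible values of the $W_j$. By averaging, there is a partition $\mathcal U$ of this set into pieces of diameter at most $r/4$ such that
\begin{equation}\label{together}
\sum_{U\in\mathcal U}\Prob(W_1,W_2,W_3\in U)\geq\frac p\kappa .
\end{equation}
If $U\in\mathcal U$ and $h\in U$, then $UU^{-1}\subseteq hB(r/2)h^{-1}$. Hence $c(UU^{-1})\leq c(B(r/2))$.

Set $s=\max I_1$, $s'=\min I_3$ and $k=s'-s$, so that $1\leq k\leq M$. For $y\in A$ define
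\[ \eta_U(y)=\xi(y)\,\Prob(W_1\in U\mid Y_s=y),\qquad\zeta_U(y)=\xi(y)\,\Prob(W_3\in U\mid Y_{s'}=y), \]
and let both functions vanish off $A$. The conditional probabilities lie in $[0,1]$ and add up to $1$ over $\mathcal U$. So $\sum_U\|\eta_U\|_2^2\leq1$ and $\sum_U\|\zeta_U\|_2^2\leq1$.

The point $W_1$ depends on the trajectory up to time $s$, and $W_3$ on the trajectory from time $s'$ on. The point $W_2$ is an equivariant function of $(Y_s,\dots,Y_{s'})$. The Markov property, (\ref{law}) and Lemma \ref{paths} therefore give
\[ \Prob(W_1,W_2,W_3\in U)\leq t^{-k}\,c(B(r/2))\,\|f^{*k}\|_2\,\|\eta_U\|_2\,\|\zeta_U\|_2 . \]
We now sum over $U$ and use $\|f^{*k}\|_2=\|\lambda(f)^{k-1}f\|_2\leq\|T\|^{k-1}\|f\|_2$. Together with (\ref{confined}) and (\ref{together}), this yields
\[ \frac p\kappa\ \leq\ \frac{(2\kappa)^k}{\|T\|^k}\;c(B(r/2))\,\|T\|^{k-1}\|f\|_2 . \]
Thus $\|\lambda(f)\|\leq C\,c(B(r/2))\,\|f\|_2$, where $C=\kappa(2\kappa)^M/p$ is independent of $r$ and $f$.

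Finally, let $f_0$ be any nonzero function supported in $B(r)$, and put $f(g)=|f_0(g)|+|f_0(g^{-1})|$. Then $\|\lambda(f_0)\|\leq\|\lambda(f)\|$ and $\|f\|_2\leq2\|f_0\|_2$. We conclude that
\[ c(B(r))\leq2C\,c(B(r/2)) \]
for all large integers $r$. By iteration, $c(B(r))$ is bounded by a polynomial in $r$.
\end{proof}

Using Lemma \ref{nagata}, we get:

\begin{corollary}\label{AN}
Every combable group of finite Assouad--Nagata dimension has property RD. In particular, this holds for automatic groups and for CAT(0) groups of finite Assouad--Nagata dimension.
\end{corollary}

\begin{corollary}\label{amenable}
If $G$ is combable and linearly decomposable, then every finitely generated amenable subgroup of $G$ is virtually nilpotent.
\end{corollary}
\begin{proof}
A finite subset $E$ of an amenable subgroup $H$ satisfies $c(E)=|E|^{1/2}$, by Kesten's criterion. Hence $|H\cap B(r)|\leq c(B(r))^2$. So $H$ has polynomial growth, and Gromov's theorem \cite{Gro} applies.
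\end{proof}

\begin{remark}
Combability cannot be dropped from Theorem \ref{main}. The lamplighter group $\Z_2\wr\Z$ has finite Assouad--Nagata dimension \cite{BDL}, but it is amenable of exponential growth and so fails property RD.
\end{remark}

\section{Injective spaces and Helly groups}

\subsection{Decomposing an injective space}

In this subsection $X$ is an injective metric space which is quasi-isometric to a finitely generated group $G$. A quasi-isometry $X\to G$ is one-to-one on sufficiently separated sets, and balls in $G$ are finite. Hence there are $\rho\geq1$ and an integer $N\geq2$ such that
\begin{equation}\label{packing}
\text{no closed ball of radius $\rho$ in $X$ contains $N$ points at mutual distances $\geq\rho$.}
\end{equation}
We define
\[ s_1=\frac1{100},\qquad s_{i+1}=\frac{s_i^2}{100},\qquad\delta=\frac{s_N}N . \]

By a \emph{graph in $X$} we mean a finite graph $\Gamma$ together with a map $x$ from its vertex set to $X$. For vertices $y,z$ we write $d(y,z)$ for $d(x(y),x(z))$. We let $D_\Gamma(y,z)\in\{0,1,\dots,\infty\}$ be the number of edges in a shortest path. We say that $\Gamma$ is \emph{$A$-H\"older} if
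\[ d(y,z)\leq A\sqrt{D_\Gamma(y,z)}\qquad\text{for all vertices } y,z. \]
Given $A>0$ and $\ell\in\N$, a pair $(y,z)$ is called \emph{$\ell$-long} in $\Gamma$ if
\[ D_\Gamma(y,z)\leq\ell\qquad\text{and}\qquad d(y,z)\geq(1-\delta)A\sqrt\ell . \]
Subgraphs will always keep all the vertices. Passing to a subgraph preserves the $A$-H\"older property and creates no new long pairs.

The first lemma shows that long pairs cannot be staggered too many times. The strict concavity of the square root is what matters here.

\begin{lemma}\label{strainer}
Let $\Gamma$ be $A$-H\"older, let $\ell\in\N$, and assume that $A\sqrt\ell\geq\rho/\delta$. There do not exist $\ell$-long pairs $(y_1,z_1),\dots,(y_N,z_N)$ and vertices $q_1,\dots,q_{N-1}$ such that, for all $j<N$,
\[ D_\Gamma(y_j,q_j)\leq s_j\ell,\qquad D_\Gamma(q_j,z_j)\leq(1-s_j+\delta)\ell,\qquad D_\Gamma(q_j,y_{j+1})\leq\delta\ell . \]
\end{lemma}
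\begin{proof}
Suppose that they exist. Divide the metric of $X$ by $A\sqrt\ell$, and write $D=D_\Gamma/\ell$. Then $d\leq\sqrt D$, and the scale $\rho$ in (\ref{packing}) becomes some $\rho'\leq\delta$.

Let $i<j\leq N$. We have
\[ D(q_i,y_j)+\delta\leq\sum_{l>i}s_l+N\delta\leq3s_{i+1}. \]
The triangle inequality then gives
\begin{gather*}
D(y_i,y_j)\leq s_i+3s_{i+1},\qquad D(z_i,z_j)\leq2,\\
D(y_i,z_j)\leq1+s_i+3s_{i+1},\qquad D(y_j,z_i)\leq1-s_i+3s_{i+1}.
\end{gather*}
Recall that $\sqrt{1+t}\leq1+t/2$ and $\sqrt{1-t}\leq1-t/2-t^2/8$ for $0\leq t\leq1$. Also $(s_i-3s_{i+1})^2/8\geq12s_{i+1}$. It follows that
\begin{equation}\label{cross}
\begin{gathered}
d(y_i,y_j)\leq0.11,\qquad d(z_i,z_j)\leq1.42,\\
d(y_i,z_j)\leq1+\frac{s_i}2+2s_{i+1},\qquad d(y_j,z_i)\leq1-\frac{s_i}2-10s_{i+1}.
\end{gathered}
\end{equation}

We now attach a radius $\alpha_j$ to $y_j$ and a radius $\beta_j$ to $z_j$, by setting
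\[ \theta_j=\sum_{l<j}\Big(\frac{s_l}2+5s_{l+1}\Big),\qquad\alpha_j=\frac14-\theta_j,\qquad\beta_j=d(y_j,z_j)-\alpha_j . \]
Then $0\leq\theta_j\leq0.01$ and $\beta_j\geq\frac34+\theta_j-\delta$. For $i<j$ we have $\delta\leq s_{i+1}$ and
\[ \frac{s_i}2+5s_{i+1}\leq\theta_j-\theta_i\leq\frac{s_i}2+6s_{i+1}. \]
Therefore
\begin{gather*}
\alpha_i+\alpha_j\geq0.48,\qquad\beta_i+\beta_j\geq1.49,\\
\alpha_i+\beta_j\geq1+\frac{s_i}2+4s_{i+1},\qquad\alpha_j+\beta_i\geq1-\frac{s_i}2-7s_{i+1}.
\end{gather*}
Compare this with (\ref{cross}). For any two of our $2N$ points with different indices, the sum of the radii exceeds the distance by at least $\delta$, hence by at least $\rho'$. For $y_j$ and $z_j$, the sum of the radii equals the distance.

By hyperconvexity, the $2N$ closed balls have a common point $x_0$. Fix $k\in\{1,\dots,N\}$. Replace $\alpha_k$ by $\alpha_k+\rho'$ and $\beta_k$ by $\beta_k-\rho'$, and add the ball $\overline B(x_0,\rho')$ to the family. The pairwise conditions still hold, so these balls have a common point $x_k$. We have
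\[ d(x_k,y_k)\geq d(y_k,z_k)-(\beta_k-\rho')=\alpha_k+\rho', \]
whereas $d(x_j,y_k)\leq\alpha_k$ for $j\neq k$. Thus $x_1,\dots,x_N$ lie in $\overline B(x_0,\rho')$ and have mutual distances at least $\rho'$. This contradicts (\ref{packing}).
\end{proof}

We say that a random subgraph $\Gamma'$ of $\Gamma$ has \emph{cost} at most $q$ if each clique of $\Gamma$ remains a clique of $\Gamma'$ with probability at least $1-q$. When random subgraphs are taken successively, the costs add up.

\begin{lemma}\label{holder}
There is a constant $C_0$, depending only on $N$, with the following property. Let $r\geq\rho$ and $b\geq2/\delta$. Let $\Gamma$ be a graph in $X$ such that $d(y,z)\leq r$ for all adjacent vertices $y,z$. Then $\Gamma$ has a random subgraph of cost at most $C_0/b^2$ which is always $br$-H\"older.
\end{lemma}
\begin{proof}
Let $v$ be the number of vertices. Assume for now that $\Gamma$ is $A$-H\"older for some $A\geq br$.

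We first remove the $\ell$-long pairs for one integer $\ell\geq(A/2r)^2$. Note that $\ell\geq1/\delta$ and $A\sqrt\ell\geq\rho/\delta$. Put $\Gamma_0=\Gamma$. Given $\Gamma_j$, let $E_j$ be the set of vertices belonging to an $\ell$-long pair of $\Gamma_j$. Choose $t_j$ uniformly in $\{0,1,\dots,\lfloor\delta\ell\rfloor\}$, and set
\[ Z_j=\{y: D_{\Gamma_j}(y,E_j)\leq t_j\}. \]
Let $\Gamma_{j+1}$ be obtained from $\Gamma_j$ by deleting the edges between $Z_j$ and its complement. A clique is cut for at most one value of $t_j$, so this step costs at most $1/(\delta\ell)$.

We claim that $\Gamma_{N-1}$ has no $\ell$-long pair. Suppose that $(y_1,z_1)$ is one. Assume inductively that $(y_j,z_j)$ is $\ell$-long in $\Gamma_{N-j}$, where $j<N$. A shortest path from $y_j$ to $z_j$ in $\Gamma_{N-j}$ has at most $\ell$ edges. By the H\"older property, it has at least $(1-\delta)^2\ell$ edges. Let $q_j$ be its vertex after $\lfloor s_j\ell\rfloor$ steps.

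The pair $(y_j,z_j)$ is also $\ell$-long in $\Gamma_{N-j-1}$, so $y_j\in Z_{N-j-1}$. No edge of $\Gamma_{N-j}$ leaves $Z_{N-j-1}$, so $q_j\in Z_{N-j-1}$ as well. Hence $\Gamma_{N-j-1}$ has an $\ell$-long pair $(y_{j+1},z_{j+1})$ with $D_{\Gamma}(q_j,y_{j+1})\leq\delta\ell$. Since $1\leq\delta\ell$, the resulting points form the configuration excluded by Lemma \ref{strainer}. This proves the claim.

We carry out this procedure successively for all integers $\ell$ of the form $\lfloor(1+\delta)^i\rfloor$ with $(A/2r)^2\leq\ell\leq2v$. The total cost is at most
\[ \sum_\ell\frac N{\delta\ell}\leq C_1\frac{r^2}{A^2}, \]
where $C_1$ depends only on $N$. The resulting graph $\Gamma'$ is $(1-\delta/2)A$-H\"older. Indeed, suppose that $d(y,z)>(1-\delta/2)A\sqrt D$, where $D=D_{\Gamma'}(y,z)$. Then $1\leq D\leq v$. Choose $\ell=\lfloor(1+\delta)^i\rfloor$ with $D\leq\ell\leq(1+\delta)D$. Then
\[ r\ell\geq d(y,z)\geq(1-\delta)A\sqrt\ell . \]
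So $\ell$ is one of the values we have treated and $(y,z)$ is $\ell$-long in $\Gamma'$, which is impossible.

Finally, the original graph is $A$-H\"older for every $A\geq r\sqrt v$. We may therefore start from $A=br(1-\delta/2)^{-J}$, with $J$ large, and repeat the above $J$ times. The costs form a geometric series with sum at most $C_0/b^2$.
\end{proof}

\begin{proposition}\label{decomp}
The space $X$ is linearly decomposable.
\end{proposition}
\begin{proof}
Let $r\geq\rho$ and let $Y\subseteq X$ be finite. Let $\Gamma^0$ be the graph on $Y$ in which two distinct points are adjacent when their distance is at most $r$, and let $x^0:Y\to X$ be the inclusion. Fix $b\geq2/\delta$ with $b^2\geq6C_0$, and set
\[ r_i=2^{-i}r,\qquad b_i=(3/2)^{i/2}\,b,\qquad h_i=b_i^2r_i/4 . \]

Suppose that we have a subgraph $\Gamma^i$ and a map $x^i:Y\to X$ sending adjacent vertices to points at distance at most $r_i$, where $r_i\geq\rho$. Lemma \ref{holder} gives a random subgraph $\Gamma^{i+1}$, of cost at most $C_0/b_i^2$, which is $b_ir_i$-H\"older for $x^i$. Write $D=D_{\Gamma^{i+1}}$. Since $b_i\sqrt D\leq(b_i^2+D)/2$, we have
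\begin{equation}\label{affine}
d(x^i(z),x^i(z'))\leq2h_i+r_{i+1}D(z,z').
\end{equation}
We define $x^{i+1}$ on each component of $\Gamma^{i+1}$, one vertex $y$ at a time, so that
\begin{align*}
d(x^{i+1}(y),x^i(z))&\leq h_i+r_{i+1}D(y,z)&&\text{for all $z$ in the component},\\
d(x^{i+1}(y),x^{i+1}(y'))&\leq r_{i+1}D(y,y')&&\text{for all $y'$ already treated}.
\end{align*}
These conditions ask for a common point of a family of closed balls. The hypothesis of hyperconvexity holds for two balls of the first kind by (\ref{affine}). In the other cases it holds by the conditions at the earlier vertices and the triangle inequality for $D$. So $x^{i+1}$ exists. It differs from $x^i$ by at most $h_i$, and sends adjacent vertices of $\Gamma^{i+1}$ to points at distance at most $r_{i+1}$.

We stop at the first $n$ with $r_n<\rho$. The total cost is at most $3C_0/b^2\leq1/2$, and
\[ d(x^n(y),y)\leq\sum_ih_i\leq b^2r\qquad(y\in Y). \]
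Transporting Lemma \ref{onescale} from $G$ to $X$, we get constants $a_0,\kappa_0$ depending only on $X$ and $\rho$, and a random partition of $x^n(Y)$ with the following properties. Its pieces have diameter at most $a_0$, and each subset of diameter at most $\rho$ lies in one piece with probability at least $1/\kappa_0$.

Pull this partition back to $Y$ by $x^n$. The pieces have diameter at most $a_0+2b^2r\leq(a_0+2b^2)r$. A set $S\subseteq Y$ of diameter at most $r$ is a clique of $\Gamma^0$. With probability at least $1/2$ it is a clique of $\Gamma^n$, and then $x^n(S)$ has diameter less than $\rho$. Hence $S$ lies in a single piece with probability at least $1/(2\kappa_0)$.
\end{proof}

\subsection{Groups with rapid decay}

\begin{theorem}\label{injective}
Every finitely generated group which is quasi-isometric to an injective metric space has property RD.
\end{theorem}
\begin{proof}
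Such a group is combable, by Subsection \ref{prelinj}, and linearly decomposable, by Proposition \ref{decomp}. So Theorem \ref{main} applies.
\end{proof}

\begin{example}\label{helly}
A connected graph is \emph{Helly} if every family of pairwise intersecting combinatorial balls has a common vertex. A group is \emph{Helly} if it acts properly and cocompactly on a locally finite Helly graph. The vertex set of a Helly graph is $1$-dense in its injective hull (see \cite{CCGHO}), so a Helly group is quasi-isometric to an injective space. Hence \emph{all Helly groups have property RD}. By Corollary \ref{amenable}, their finitely generated amenable subgroups are virtually nilpotent.
\end{example}

\begin{example}\label{artin}
Huang and Osajda \cite{HO} have shown that weak Garside groups of finite type and Artin groups of FC type are Helly. All these groups therefore have property RD. This applies to every Artin group of spherical type, including the exceptional types $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ and $H_4$. It also applies to braid groups of well-generated complex reflection groups, and to fundamental groups of complements of complexified finite simplicial hyperplane arrangements.
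\end{example}

\begin{example}
Mapping class groups, and hierarchically hyperbolic groups in general, act metrically properly and coboundedly on injective spaces \cite{HHP}. Theorem \ref{injective} thus recovers the theorem of Behrstock and Minsky \cite{BM}.
\end{example}

\begin{example}\label{lattices}
Euclidean buildings and homogeneous Hadamard manifolds have finite Assouad--Nagata dimension, and so do their finite products \cite[2.6, 3.3 and 3.6]{LS}. These products are CAT(0). By Subsection \ref{combings}, Lemma \ref{nagata} and Theorem \ref{main}, every finitely generated group quasi-isometric to one of them has property RD. Groups acting properly and cocompactly on symmetric spaces of noncompact type or on affine buildings, for which property RD was conjectured by Valette \cite[Conjecture 7]{Val}, are a special case.
\end{example}

\section{Back to the heat equation}

We use the notation of \cite{BC2}. Let $\sigma$ be a normalized circle-valued $2$-cocycle on $G$ and let $\Lambda_\sigma$ be the associated projective regular representation. It generates the C*-algebra $C^*_r(G,\sigma)$ and the von Neumann algebra $\mathrm{vN}(G,\sigma)$. For $x\in\mathrm{vN}(G,\sigma)$ we put $\widehat x=x\delta_e\in\ell^2(G)$ and $\|x\|_\tau=\|\widehat x\|_2$. Convergence of a series indexed by $G$ means unconditional convergence in operator norm.

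Given $\psi:G\to[0,\infty)$, let $\mathcal C$ be the space of those $x\in C^*_r(G,\sigma)$ for which the series
\[ H_\psi(x)=-\sum_{g\in G}\psi(g)\,\widehat x(g)\,\Lambda_\sigma(g) \]
converges. The deduction of the following result from property RD is essentially that of \cite{BC1, BC2}. What is new is the class of groups.

\begin{theorem}\label{heat}
Let $G$ be combable and linearly decomposable, for instance a Helly group. Assume that $\psi(g)/\log(2+|g|)\to\infty$ as $|g|\to\infty$, and let $x_0\in\mathrm{vN}(G,\sigma)$. Then
\[ u(t)=\sum_{g\in G}e^{-t\psi(g)}\,\widehat{x_0}(g)\,\Lambda_\sigma(g) \]
converges for every $t>0$. Moreover, $u$ is the unique norm-differentiable function $(0,\infty)\to\mathcal C$ such that
\[ u'(t)=H_\psi(u(t))\quad(t>0),\qquad\lim_{t\to0^+}\|u(t)-x_0\|_\tau=0 . \]
\end{theorem}
\begin{proof}
By Theorem \ref{main}, the estimate (\ref{sobolev}) holds for some $s$. Let $\ell^2_s$ be the Hilbert space with norm $\|(1+|\cdot|)^sf\|_2$. For finitely supported $f$ we have $\|\sum_gf(g)\Lambda_\sigma(g)\|\leq\|\lambda(|f|)\|$. Hence $\sum_gf(g)\Lambda_\sigma(g)$ converges for every $f\in\ell^2_s$, and defines a bounded linear map $\ell^2_s\to C^*_r(G,\sigma)$.

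For $j=0,1,2$, the function $(1+|\cdot|)^s\psi^je^{-t\psi}$ is bounded on $G$, uniformly for $t$ in compact subsets of $(0,\infty)$. By Taylor's formula, $t\mapsto e^{-t\psi}\widehat{x_0}$ is therefore a differentiable map into $\ell^2_s$, with derivative $-\psi e^{-t\psi}\widehat{x_0}$. This shows that $u(t)\in\mathcal C$ and $u'(t)=H_\psi(u(t))$. The initial condition follows by dominated convergence in $\ell^2(G)$.

For any solution, the Fourier coefficient at $g$ solves the equation $y'=-\psi(g)y$ and tends to $\widehat{x_0}(g)$ as $t\to0^+$. This gives uniqueness.
\end{proof}

\begin{example}
The theorem applies to $\psi=|\cdot|^\alpha$ for any $\alpha>0$, for instance on any Artin group of FC type. The function $\psi$ need not be negative definite, and $G$ may have property (T). If $\psi$ is as in the theorem and is also normalized and negative definite, then $(G,\sigma)$ has the heat property with respect to $\psi$ in the sense of \cite{BC2}. For $x_0\in C^*_r(G,\sigma)$, the initial value is then attained in operator norm.
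\end{example}

\section{Further questions and comments}

\noindent{\bf 6.1}\, We have not proved that all CAT(0) groups, or all automatic groups, have property RD. Both classes are combable, so by Theorem \ref{main} it would suffice to show that they are linearly decomposable. Peteranderl and Stadler \cite{PS} have recently shown that CAT(0) groups have property A. Our argument needs a linear relation between the scale and the size of the pieces, which property A does not provide. The proof of Lemma \ref{strainer} uses hyperconvexity in an essential way and does not carry over. Is every combable group linearly decomposable?

\medskip\noindent{\bf 6.2}\, The degree of the polynomial obtained in Theorem \ref{main} depends on a Ramsey number and is certainly far from optimal. For $\widetilde A_2$ groups, a sharp bound is known \cite{BN}. What is the optimal degree for an Artin group of spherical type?

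\medskip\noindent{\bf 6.3}\, When $G$ has property RD, the space $\ell^2_s$ is, for large $s$, a Banach algebra with the same K-theory as $C^*_r(G)$ \cite{Laf0}. For the groups of Theorem \ref{injective}, the Baum--Connes conjecture is thus reduced to its analogue for this unconditional completion. Lafforgue \cite{Laf} proves that analogue for groups acting suitably on strongly bolic spaces. We do not know whether it holds for all Helly groups.

\medskip\noindent{\bf 6.4}\, For $\psi=|\cdot|$, Theorem \ref{heat} only gives the initial condition in the norm $\|\cdot\|_\tau$. Convergence in operator norm for all $x_0\in C^*_r(G)$ amounts to the uniform boundedness of the multipliers $e^{-t|\cdot|}$ as $t\to0^+$. This holds for hyperbolic groups \cite{Oz}. Does it hold for Artin groups of spherical type, with a suitable length function?

\end{document}
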